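\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\ran}{ran}
\setlist{itemsep=1pt,topsep=3pt}

\title{The minimum number of cycle lengths\\ in Hamiltonian graphs of minimum degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jacobson and Lehel asked in 1999 how few cycle lengths a regular Hamiltonian graph on $n$ vertices can have, and Verstra\"ete raised the same problem for graphs of minimum degree at least $3$. Buci\'c, Gishboliner and Sudakov proved a lower bound of $n^{1-o(1)}$, which was recently improved to $cn$ for a small constant $c>0$. We find the exact answer for large $n$: every Hamiltonian graph of minimum degree at least $3$ has at least $\lceil n/6\rceil+3$ cycle lengths, and this is best possible.
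\end{abstract}

\section{Introduction}

The \emph{cycle spectrum} $\cC(G)$ of a graph $G$ is the set of lengths of its cycles. In dense graphs, a Hamilton cycle tends to force a complete spectrum. The classical example is Bondy's theorem \cite{Bondy} that a Hamiltonian graph with $n$ vertices and at least $n^2/4$ edges has cycles of all lengths from $3$ to $n$, unless it is $K_{n/2,n/2}$. Sparse Hamiltonian graphs can miss most lengths, and the problem is then to decide how many must remain.

In 1999, Jacobson and Lehel asked for the minimum of $|\cC(G)|$ over $k$-regular Hamiltonian graphs on $n$ vertices, especially for $k=3$, and conjectured that it is linear in $n$ (see \cite{BGS,MPRRW}). Their cubic example is as follows. Take $t$ copies of $K_{3,3}$, delete an edge $a_ib_i$ from the $i$th copy, and add the edges $b_ia_{i+1}$, with indices modulo $t$. A cycle inside one copy has length $4$ or $6$. Every other cycle crosses each copy along a path of length $3$ or $5$. So for $n=6t$ there are $n/6+3$ cycle lengths. Contracting up to five of the added edges changes neither this count nor the Hamiltonicity. Hence for every large $n$ there is a Hamiltonian graph of minimum degree $3$ with $\lceil n/6\rceil+3$ cycle lengths.

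Verstra\"ete \cite{V} conjectured that a linear lower bound holds whenever $\delta(G)\ge3$. For a long time the best bounds had order $\sqrt n$; see \cite{GKN,MPRRW}. Buci\'c, Gishboliner and Sudakov \cite{BGS} improved this to $n^{1-o(1)}$. The conjecture was recently proved by Chen, Hao and Shan \cite{CHS}, who obtained $10^{-13}n$ lengths, even among cycles through a prescribed edge, and by Li, Yu and Zhou \cite{LYZ}. We show that the example above is exactly optimal.

\begin{thm}\label{thm:main}
For all sufficiently large $n$, every $n$-vertex Hamiltonian graph $G$ with $\delta(G)\ge3$ satisfies
\[
|\cC(G)|\ge\lceil n/6\rceil+3 .
\]
\end{thm}

No bound on the maximum degree is assumed. In particular, Theorem \ref{thm:main} answers the question of Jacobson and Lehel for cubic graphs whose order is a large multiple of $6$. The proof uses the linear bounds of \cite{CHS,LYZ}, but the values of their constants play no role.

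\section{Outline and main ideas}

Fix a Hamilton cycle and a chord at each vertex. Almost all the work goes into a stability statement: if $|\cC(G)|\le n/6+o(n)$, then the cycle has $n/6-o(n)$ non-overlapping chords of span $3$, as in the example. The exact bound follows quickly from this.

As in \cite{BGS}, we would like to use closely spaced lengths from one part of the cycle to fill the gaps between lengths from another part. Suppose that a small part of the graph supplies nearly half of the integers in an interval of linear length. It is then enough to shorten the rest of the cycle gradually. We show that one can cover a range noticeably longer than $n/3$ in this way, unless the chords of span $3$ are already present (Lemma \ref{lem:range}).

Such a supply of lengths exists whenever a section of a cycle has many edges to a path outside the cycle, provided that these edges are not concentrated on a few vertices (Lemma \ref{lem:full}). If this situation cannot be created cheaply, the graph is very structured. After rerouting the cycle, almost every chord is short, or ends in one of boundedly many \emph{hubs}, or belongs to one of boundedly many non-crossing, ladder-like \emph{strips}.

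We count the lengths produced by these structures directly (Lemmas \ref{lem:section} and \ref{lem:strip}). The difficulty is that lengths coming from hubs may coincide with lengths coming from strips. This can only happen when a path uses one side of some part of a strip and omits the other. In that case Lemma \ref{lem:full} shows that the spectrum has local density at least $\frac12$, which pays both for the hubs (density at most $\frac13$) and for the strips (density at most $\frac16$).

\section{Preliminaries}

\paragraph{Limits.}
We work with a sequence of graphs on at most $n$ vertices, where $n\to\infty$. To avoid passing to subsequences repeatedly, we take limits along a fixed non-principal ultrafilter, and assertions are meant to hold for a set of indices in this ultrafilter. Thus bounded sequences of numbers converge, and bounded sequences of measures on a compact metric space converge weakly. Every non-negative quantity is either $o(n)$ or $\Omega(n)$. An assertion which holds for every fixed $K$ also holds when $K\to\infty$ slowly enough.

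\paragraph{Paths.}
We write $|P|$ for the number of edges of a path $P$, and identify its vertices with consecutive integers. Subpaths are called \emph{sections}. The \emph{span} of a chord is the distance between its ends along $P$. Two chords \emph{cross} if their four ends are distinct and alternate. A \emph{route} of $P$ is any path $P'$ with the same ends, and its \emph{saving} is $|P|-|P'|$. A route is \emph{monotone} if it visits only vertices of $P$, in increasing order.

Some vertices $v$ will be designated as \emph{owners}. Each owns one edge $vt(v)$, and $t(v)$ is its \emph{target}. To \emph{forget} an owner means to remove this designation.

We use two standard reroutings. Given chords $ab,a'b'$ with $a<a'<b<b'$, the \emph{exchange} visits $a,b,a',b'$ in this order, moving alternately along chords and along $P$. Given chords $ab,a'b',uv,u'v'$ with $a<a'<u<u'<b'<b<v'<v$, the \emph{double exchange} visits $a,b,v',u',b',a',u,v$ in the same manner. Each omits exactly the vertices lying strictly between a letter and its primed version.

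Let $X,Y$ be disjoint paths. Two edges $xy,x'y'$ between them, with $x<x'$ on $X$, form an \emph{ear}. Replacing $X[x,x']$ by the detour through $Y[y,y']$ changes the length of $X$ by $\Delta(x,x')=|y-y'|+2-(x'-x)$. Three edges $x_iy_i$ with $x_1<x_2<x_3$ form a \emph{monotone triple} if $y_2$ lies weakly between $y_1$ and $y_3$. In this case
\begin{equation}\label{eq:two}
\Delta(x_1,x_2)+\Delta(x_2,x_3)-\Delta(x_1,x_3)=2 .
\end{equation}
By the Erd\H{o}s--Szekeres theorem, any five edges with distinct ends on $X$ contain a monotone triple.

\begin{thm}[{\cite[Theorem 1.3 and Lemma 2.1]{CHS}, \cite[Theorem 3.1]{LYZ}}]\label{thm:linear}
There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If a set of chords of a path is incident with $m$ vertices, then the routes using only the path and these chords have at least $1+cm$ lengths.
\item Let $X,Y$ be disjoint paths joined by $m$ edges with distinct ends on $X$. In the graph so formed, the paths from a given end of $X$ to a given end of $Y$ have at least $cm$ lengths.
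\end{enumerate}
\end{thm}

After decreasing $c$, we may add:
\begin{enumerate}[label=(\alph*),start=3]
\item \emph{In the situation of (b), the routes of $X$ have at least $cm$ lengths.}
\end{enumerate}
Indeed, let $xy$ be the last joining edge along $X$. One of the two sections from $y$ to an end of $Y$ receives at least half of the other edges. Apply (b) to this section and the part of $X$ before $x$.

\begin{thm}[Lev \cite{Lev}]\label{thm:lev}
Let $A_1,\dots,A_k\subseteq[0,D]$ be sets of at least $q\ge3$ integers each, none contained in an arithmetic progression of difference greater than $1$. If $k\ge2\lceil(D-1)/(q-2)\rceil$, then $A_1+\dots+A_k$ contains $k(q-1)+1$ consecutive integers.
\end{thm}

We close this section with two lemmas on divisibility. The first is a relative of \cite[Lemma 2.2]{CHS}; we need its precise constant.

\begin{lem}\label{lem:rigid}
Suppose that $m$ vertices of a path $P$ each own a chord to a later vertex, and that all routes using these chords have savings divisible by some $d\ge3$. Then the monotone routes have at least $m/2$ different positive savings. In particular, a shortest monotone route $P'$ satisfies $m\le2(|P|-|P'|)/d$.
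\end{lem}

\begin{proof}
Let $v$ be the last owner, let $X$ be the route using only the chord $vt(v)$, and let $Y$ be the omitted section. Suppose that two other owners have targets in $Y$. Their edges, together with one of the two edges of $P$ joining $Y$ to $v$ and to $t(v)$, form a monotone triple. Then \eqref{eq:two} gives $d\mid2$, a contradiction. So at least $m-2$ of the chords are chords of $X$, and induction applies.
\end{proof}

\begin{lem}\label{lem:runs}
Let $T_1,\dots,T_k$ be sets of integers with $0\in T_i\subseteq[0,L_i]$. Suppose that $\sum L_i=O(n)$ and that $L_i=o(n)$, uniformly, whenever $T_i\ne\{0\}$. Fix $\eps>0$. Let $i_0$ be the least index with $\sum_{i\le i_0}(|T_i|-1)\ge\eps n$, or $i_0=k$ if there is none. Then there are a fixed $\eta>0$ and an integer $0\le\tau\le\eps n$ such that the indices after $i_0$, with $O(1)$ exceptions, split into $O(1)$ intervals, called \emph{runs}. Each run has $\sum L_i\le\eta n/3$ and has a \emph{modulus} $d=O(1)$ such that
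\begin{enumerate}[label=(\roman*)]
\item $T_i\subseteq d\mathbb Z$ for every $i$ in the run;
\item the sum of the sets preceding the run contains $\tau+j$ for every multiple $j$ of $d$ with $|j|\le\eta n$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $i_0<k$. For a small fixed $\delta>0$, the indices $i\le i_0$ with $|T_i|-1\ge\delta L_i$ satisfy $\sum L_i\ge\eps n/2$. For a large fixed $q$, form $q$ disjoint groups of them, each with $\sum L_i=(1+o(1))\eps n/(3q)$. Since $|A+B|\ge|A|+|B|-1$, the sumset of each group has density at least $\delta$ in its interval. Its greatest common divisor is therefore at most $1/\delta$, and at least $\delta q$ groups have the same greatest common divisor $d_0$. By Theorem \ref{thm:lev}, $T_1+\dots+T_{i_0}$ contains a progression of difference $d_0$ with $\Omega(n)$ terms inside $[0,\eps n]$. Let $\tau$ be a middle term, and choose $\eta$ so that the progression extends at least $2\eta n$ to either side of $\tau$.

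Set aside the $O(1)$ later indices with $L_i>\eta n/3$, and split the others into $O(1)$ intervals with $\sum L_i\le\eta n/3$. Within each interval, add the sets one at a time modulo $d_0$. The partial sum contains $0$ and grows at most $d_0$ times; set aside the indices at which it grows. On each remaining run the partial sum is constant. Its stabiliser $d\mathbb Z/d_0\mathbb Z$ is contained in it, and contains the residues of all the sets in the run. This gives (i), and together with the progression it gives (ii).
\end{proof}

\section{Counting cycle lengths}

We first prove the lemmas described in the outline, and then combine them.

\subsection{The main lemmas}

Call a set of integers \emph{$\eps$-full} if, for some $D=\Omega(n)$, it contains at least $(\frac12-\eps)D$ out of some $D$ consecutive integers. The next proof uses the subadditivity argument of Erd\H{o}s and Heilbronn \cite{EH}.

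\begin{lem}\label{lem:full}
Let $X,Y$ be disjoint paths. Suppose that $\Omega(n)$ owners on $X$ have targets on $Y$, and that every vertex is the target of $o(n)$ of them. Then, for every fixed $\eps>0$, the lengths of the routes of $X$ in $G[X\cup Y]$ form an $\eps$-full set.
\end{lem}

\begin{proof}
Let the number of owners be at least $\delta n$. Choose $\sigma>0$ small in terms of $\delta$ and $\eps$, then $K$ large, and put $\gamma=\delta/(100K)$. For a large integer $M$, let $D=\lceil n/M\rceil$. Cut $X$ into at most $M$ \emph{windows} of at most $D$ vertices. Cut $Y$ into at most $3M$ sections, called \emph{colours}, each having at most $D$ vertices and containing the targets of at most $2D$ owners. Give each owner the colour of its target. A pair consisting of a window and a colour is \emph{heavy} if it has at least $\gamma D$ owners.

\emph{Case 1: for every large fixed $M$, the heavy pairs have at least $\delta n/2$ owners.} Let $M\to\infty$ slowly. Greedily choose at least $\delta M/7$ heavy pairs with distinct windows and distinct colours. For the $i$th pair, let $T_i$ be the set of lengths of routes of its window through its colour, translated to have minimum $0$. These routes can be chosen independently. We have $T_i\subseteq[0,2D]$, and $|T_i|\ge c\gamma D$ by (c). By \eqref{eq:two}, the greatest common divisor of $T_i$ is at most $2$. Lemma \ref{lem:runs}, with a sufficiently small parameter, now produces a run of modulus at most $2$, and its part (ii) finishes this case.

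\emph{Case 2: for arbitrarily large fixed $M$, the other pairs have at least $\delta n/2$ owners.} Fix such an $M$, large in terms of $K$, and forget the owners in heavy pairs. Cut $X$ and $Y$ into $O(1/\delta)$ sections, made of whole windows or colours, each involving at most $\delta n/16$ owners. Some two sections $X_0,Y_0$ are joined by $\Omega(\delta^3n)$ owned edges. By (c), rerouting $X_0$ through $Y_0$ gives a set $S$ of $\Omega(\delta^3n)$ lengths of routes of $X$, with an absolute implied constant. Declare $X_0$ and $Y_0$ used. Cut the rest of $X$ into at most $K$ \emph{stretches}, each consisting of at most $2M/K$ consecutive windows.

For an integer $v$, put $\|v\|=|(S+v)\setminus S|/|S|$. Then $\|-v\|=\|v\|$ and $\|u+v\|\le\|u\|+\|v\|$. Suppose that an unused stretch has a route through at most two unused colours which changes its length by some $v$ with $\|v\|>\sigma$. Replace $S$ by $S\cup(S+v)$, declare the stretch and the colours used, and repeat. The set $S$ always consists of lengths of routes of $X$, so the number of rounds is bounded in terms of $\delta$ and $\sigma$. As $K$ and $M$ are large, at the end at least $\delta n/4$ owners have an unused stretch and an unused colour. Fix a stretch with at least $\delta n/(4K)$ of these owners, and consider only them. Five have the same colour, so \eqref{eq:two} gives $\|2\|\le3\sigma$.

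At most $6M\gamma D$ owners lie in the first or last window of this stretch in which their colour occurs. Hence some window has at least $\delta D/13$ owners whose colours occur in the stretch both before and after that window. Among these colours, take the one which reappears first after the window. Let it reappear at $\bar a$, and let $a$ be an owner of this colour before the window. The owners of the other such colours in the window form a set $F$ with $|F|\ge\delta D/20$. Each $x\in F$ has an owner $\bar x$ of its colour with $a<x<\bar a<\bar x$. The exchange along the two ears changes the length by
\[
\Delta(a,\bar a)+\Delta(x,\bar x)+2(\bar a-x).
\]
Each ear can also be used alone, so $\|2(\bar a-x)\|\le3\sigma$.

It follows that $\|2j\|\le6\sigma$ for all $j\in B=(F-\min F)\cup\{1\}$. By Theorem \ref{thm:lev}, the sum of $k=k(\delta)$ copies of $B$ contains $D+1$ consecutive integers. Thus $\|2j\|\le12k\sigma\le\eps$ for $1\le j\le D$. By averaging, some $s\in S$ has $s+2j\in S$ for at least $(1-\eps)D$ of these $j$.
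\end{proof}

We turn to gradual shortening. Given $D=\Omega(n)$, let the \emph{range} $\ran(Q)$ of a path $Q$ be the number of integers $\ell<|Q|$ for which some route of $Q$ has length in $[\ell-D,\ell]$.

Suppose that $|Z|=o(n)$ and that some vertices outside $Z$ are marked. Let $Q=Q_0,Q_1,\dots$ be routes for which the sets $V(Q_i)\setminus Z$ decrease, the $i$th step losing $a_i\le D/2$ marked vertices. Then
\begin{equation}\label{eq:range}
\ran(Q)\ge\sum_i a_i-o(n).
\end{equation}
Indeed, the $a_i$ consecutive integers starting at $|V(Q_i)\cup Z|$ lie at most $D$ above $|Q_i|$. These intervals are disjoint and do not extend beyond $|Q|+|Z|$.

The next lemma rests on Thomason's lollipop argument \cite{Thomason}, in the form introduced by Thomassen \cite{Thomassen}. This method was applied to nearly spanning cycles in \cite{GKN}.

\begin{lem}\label{lem:lollipop}
If a path $Q$ has $m$ owners whose targets lie in a set $Z$ of size $o(n)$, then $\ran(Q)\ge m-o(n)$.
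\end{lem}

\begin{proof}
Add the ends of $Q$ to $Z$ and forget the owners in $Z$. By \eqref{eq:range}, it suffices to prove the following for a large fixed $C$. If a route $Q'$ contains more than $C|Z|$ owners, then some route within $V(Q')\cup Z$ omits between $1$ and $D/2$ of them.

If two owners have the same target outside $Q'$ and are separated by between $1$ and $D/2$ owners, we use this ear. So we may assume that only $O(|Z|)$ owners have targets outside $Q'$. Call the other owners \emph{active}. Let $A_1,\dots,A_q$ be the components of $Q'-Z$ with at least four active owners, so $1\le q\le|Z|$. Let $K_0,\dots,K_q$ be the sections which remain when they are removed. Trim each $A_i$ to the section between its second and its penultimate active owner. Each end $u$ of a trimmed $A_i$ has two \emph{connections} to the sections $K_j$: one along $Q'$, and the edge $ut(u)$.

A \emph{tour} goes from $K_0$ to $K_q$ along connections, visits every $K_j$ once, and traverses every $A_i$ once from end to end. By moving along $K_j$ between the points of entry and exit, we turn a tour into a route which omits $O(|Z|)$ owners. One tour gives $Q'$. Any other tour uses some edge $ut(u)$, and so omits the active owner trimmed off at $u$. It therefore suffices to show that the number of tours is even.

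Define a \emph{partial tour} in the same way, but without its last connection and $K_q$. It stops at an end $u$ of some $A_i$. Consider a partial tour together with one of the two connections at $u$. If the connection leads to $K_q$, we obtain a tour. If it leads to another $K_j$, add it and delete the connection by which the partial tour leaves $K_j$. This gives a different partial tour, from which the deleted connection leads back to the original one. So the pairs which do not give tours are matched with each other, and the total number of pairs is even.
\end{proof}

Chords are \emph{non-overlapping} if the sections which they span are edge-disjoint.

\begin{lem}\label{lem:range}
Let $G$ have vertex set $V(P)\cup Z_0$, where $P$ is a path and $|Z_0|=O(1)$. Suppose that $P$ has $m$ owners, none owning an edge of $P$. Then $\ran(P)\ge m/4-o(n)$. If no owned chord has span $2$, and $P$ has at most $s$ non-overlapping chords of span $3$, then
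\[
\ran(P)\ge\tfrac38m-\tfrac14s-o(n).
\]
\end{lem}

\begin{proof}
\emph{Step 1: large savings.} Cut $P$ into \emph{beads} of $\lambda=\lceil n^{1/10}\rceil$ vertices, the last possibly shorter. A \emph{link} of a route $Q$ is a path of length at most $\lambda+1$ which meets $Q$ exactly in its two ends. We treat links like chords. Start with $Q=P$. While possible, replace $Q$ by a route which lies in the union of $Q$ and at most four links and saves between $\sqrt n$ and $D$. Let $Q$ be the final route and put $r=|P|-|Q|$.

There are at most $\sqrt n$ rounds, so the beads meeting the links used have $O(n^{0.7})$ vertices. Every other bead is a section of $Q$ or is disjoint from $Q$. No link of $Q$ has span in $[2\sqrt n,D]$. Call a link \emph{long} if its span exceeds $D$.

\emph{Step 2: the long links.} Cut $Q$ into $O(\log n)$ \emph{blocks} of at most $n/\log n$ vertices. A pair of blocks is \emph{thick} if they are joined by at least $10\sqrt n$ disjoint long links. A block is \emph{thick} if it belongs to a thick pair, and \emph{thin} otherwise. For each thick pair choose three long links whose ends in the first block are pairwise at least $4\sqrt n$ apart. Choosing greedily, we can make all the chosen links disjoint. The three links of a pair are nested, since otherwise an exchange would continue Step 1.

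The middle links of different thick pairs do not cross. Suppose that two of them did. The two pairs share at most one block. Next to each middle link take a second link of its triple, such that in the shared block, if there is one, its end lies farther from the other middle link. These four links allow a double exchange, which would again continue Step 1.

For each pair of blocks which is not thick, choose a maximal family of disjoint long links between them. Let $Z$ consist of $Z_0$ and all beads meeting $Z_0$ or a link used or chosen so far. Then $|Z|=o(n)$. Forget the owners in $Z$ and those within $2\sqrt n$ of an end of a block. By maximality, an owner in a thin block now has its target
\begin{enumerate}[label=(\roman*)]
\item in $Z$, or
\item outside $Z$ and in its own block, or
\item in a bead disjoint from $Q$ and $Z$.
\end{enumerate}
Maximality also shows that owners of type (iii) with targets in the same bead lie in the same block. Reversing $Q$ if necessary, assume that at least half of the owners of type (ii) are \emph{forward}, meaning that they precede their targets. Let $b$ be the number of owners of type (iii).

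\emph{Step 3: the thin blocks.} Walk along each thin block. On reaching a forward owner of type (ii), jump along its chord. If $b>r$, we also make jumps of a second kind. On reaching an owner of type (iii) which is not the last such owner with target in its bead, jump through the bead to that last owner. Let $Q^*$ be the resulting route. Each bead is used at most once, so the jumps through beads have total length at most $r+o(n)$.

Say that a jump from $v$ to $v'$ covers the vertices in $[v,v')$. Let there be $J$ jumps along chords, covering $U_1$ vertices, and let the jumps through beads cover $U_2$ vertices. Let $m_1$ be the number of uncovered owners of type (i), and let $T$ be the number of vertices in thick blocks. Charge $2$ to each forward owner of type (ii), and $1$ to each owner of type (i) or (iii). The total charge is at least $m-r-T-o(n)$. If $b\le r$, it is at most $2U_1+m_1+r$. If $b>r$, all but $o(n)$ owners of type (iii) are covered, so the charge is at most $2U_1+2U_2-b+m_1+o(n)$. Put $U=r$ in the first case and $U=U_2$ in the second. In both cases
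\[
m\le2U+2U_1+T+m_1+o(n),\qquad |P|-|Q^*|\ge U+U_1-J-o(n).
\]
We passed from $P$ to $Q^*$ by changes of length at most $D$, so $\ran(P)\ge|P|-|Q^*|+\ran(Q^*)$.

\emph{Step 4: the range of $Q^*$.} Lemma \ref{lem:lollipop} gives $\ran(Q^*)\ge m_1-o(n)$. Alternatively, shortcut $Q^*$ along the middle links, in increasing order of span. They are long and do not cross, so any family of them in which no two are nested has size $O(1)$. Every thick block contains an end of a middle link. Hence each shortcut deletes vertices from only $O(1)$ thick blocks, and the final route meets only $O(1)$ thick blocks. By \eqref{eq:range}, $\ran(Q^*)\ge T-o(n)$. Averaging the two estimates, we obtain
\[
\ran(P)\ge m/2-J-o(n),\qquad \ran(P)\ge U_1-J-o(n).
\]
Since $U_1\ge2J$, adding these inequalities proves the first assertion. For the second, note that $Q$ has only $o(n)$ edges outside $P$. So $o(n)$ of the $J$ chords have span $2$ on $Q$, and at most $s+o(n)$ have span $3$. Thus $U_1-J\ge3J-s-o(n)$. Now add three times the first inequality to the second.
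\end{proof}

The last two lemmas count lengths when no full set is available. Let $W$ be a section of a path $Q$, and let $Z$ be a set of vertices, each lying after $W$ on $Q$ or outside $Q$. Suppose that the owners in $W$ have targets in $W\cup Z$. A route of $Q$ is \emph{admissible} for $W$ if it follows $Q$ to the first vertex of $W$, then moves along edges of $W$ and edges owned in $W$, and finally follows $Q$ from some vertex to the end. Its length is at most $|Q|+|Z|$.

\begin{lem}\label{lem:section}
In this setting let $|Z|=h=O(1)$. Suppose that $W$ has $m$ owners, each having its target in $Z$ or owning a chord of span $o(n)$ to a later vertex of $W$. Suppose also that the lengths of routes of $W$ in $G[W]$ contain no progression of difference at most $2$ with $\Omega(n)$ terms. Then some admissible route saves at least $m-o(n)$, and the admissible routes have at least $m/3-o(n)$ lengths. If $Z=\emptyset$, they have at least $m/2-o(n)$ lengths.
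\end{lem}

\begin{proof}
Fix $\eps>0$ with $1/\eps$ a large even integer. It suffices to prove the bounds with error $O(\eps n)$. Call an owner \emph{short} if its target is in $W$. Cut $W$ into sections of length $o(n)$, chosen long enough that only $o(n)$ short owners have targets in a different section, and forget these owners. Apply Lemma \ref{lem:runs} to the sets of savings of the sections, using the chords owned inside them. The first $i_0$ sections form an initial part $W_0$, which has $O(\eps n)$ short owners by Theorem \ref{thm:linear}(a). By our hypothesis, every run has modulus $d\ge3$. We work from right to left, maintaining an admissible route $Q'$ which contains the part of $W$ not yet treated.

\emph{The runs.} Divide each run into at most $2h+1$ parts, each of which either has only short owners or begins and ends with owners of the same target in $Z$. To do so, go from the first owner with target in $Z$ to the last owner with that target, and repeat. Forget the $o(n)$ short owners with targets in another part. Let $V$ be the next part, with $L$ vertices and $\mu$ owners, and let $Q''$ be a shortest route of $Q'$ admissible for $V$. We claim that $|Q'|-|Q''|\ge\mu-O(1)$, and that the interval
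\begin{equation}\label{eq:interval}
\bigl[\,|Q''|-\tau,\ |Q'|-\tau\,\bigr)
\end{equation}
contains at least $\mu/3-O(1)$ admissible lengths. We then replace $Q'$ by $Q''$.

If $V$ has only short owners, the claim follows from Lemmas \ref{lem:rigid} and \ref{lem:runs}, even with $\mu/2$ lengths. Otherwise the common target of the ends of $V$ gives a saving of at least $L-O(1)$. Cut $V$ into periods of $d$ vertices. The \emph{pattern} of a period records, for each position, its target in $Z$, if any. Among the patterns occurring at least six times, choose one with the largest number $k$ of positions having such a target. (If no pattern occurs six times, then $L=O(1)$.) Applying Lemma \ref{lem:rigid} to the short owners gives
\begin{equation}\label{eq:mu}
\mu\le(k+2)L/d+O(1).
\end{equation}

Suppose that $k\ge1$, and fix six copies of the pattern. Let $z$ be the last of its targets on $Q'$, and continue from $z$ along $Q'$. If none lies on $Q'$, let $z$ be any of them, and continue from $z$ through an owner in the sixth copy and then along $Q'$. In either case the continuation avoids the first five copies and the other targets of the pattern. Let $A\subseteq\mathbb Z/d\mathbb Z$ be the positions with target $z$, and let $B$ be the other $k-|A|$ positions with targets in $Z$. Up to a common shift, we can reach $z$ by paths with the following lengths modulo $d$, for every $a\in A$:
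\begin{itemize}
\item $a$, by going directly to $z$;
\item $a+b-b'+2$, where $b,b'\in B$ have the same target, by first using an ear between two copies;
\item $a+4$, if $B$ has at least two targets, by using two such ears with $b=b'$;
\item $2b-a+2$ for $b\in B$, by going from position $b$ in the first copy through its target to position $b$ in the third, and then backwards to position $a$ in the second.
\end{itemize}
Let $\rho$ be the number of residues obtained. The corresponding routes have lengths within $L+O(1)$ of each other, between $|Q''|$ and $|Q'|+h$. By Lemma \ref{lem:runs}(ii), the interval \eqref{eq:interval} contains at least $\rho L/d-O(1)$ admissible lengths. If $k=0$, the same holds with $\rho=1$, using $Q'$ itself.

If $\rho\ge d/2$, the claim follows. Otherwise no non-empty set of at most $\rho$ residues is closed under adding $2$. If the pattern has at most one target, then $k\le\rho$. If it has two, then $|A|\le\rho-1$ and $|B|\le\rho$. If it has at least three, then $|A|\le\rho-2$ and $|B|\le2\rho$. In all cases $k+2\le3\rho$, and \eqref{eq:mu} proves the claim.

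\emph{The initial part.} Forget the short owners of $W_0$. We may assume $h\ge1$. Cut $W_0$ into windows of $R$ vertices, and each window into $1/\eps$ equal parts. Call a window \emph{even} if, for every $z\in Z$, the number of owners with target $z$ in each part differs from its average over the parts by less than $\eps^2R/h$. There is a fixed $R\ge\eps^{-2}$ for which the even windows cover all but $2\eps n$ vertices of $W_0$. This is the usual energy argument, as in \cite{APP}. For $R=\eps^{-j}$, sum over all vertices and all $z$ the square of the density of owners with target $z$ in the window of that vertex. Up to $O(1)$, this sum lies in $[0,n]$ and is non-increasing in $j$. It drops by at least $\eps^4n/h^2$ whenever the windows which are not even cover $\eps n$ vertices.

Call a target \emph{popular} in a window if it has at least $\eps R/h$ owners there. In an even window it then has owners in every part. Treat the even windows having a popular target from right to left. Let $z$ be the last popular target on $Q'$, and continue from it along $Q'$. If there is none on $Q'$, take any popular $z$, and continue from it through an owner in the last part. Let $Q''$ go to $z$ from an owner $a_0$ in the first part and then follow this continuation. It saves $(1-O(\eps))R$ or more, and it avoids all parts of the window except the first and the last. All later routes avoid them too.

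Let the window have $\alpha$ owners with target $z$, and $\beta$ owners with other popular targets. Going to $z$ from each of the former gives $\alpha$ lengths. For all but $O(1)$ windows, an already treated window has the same pattern; write $\bar x$ for the copy of $x$ in it. Fix an owner $s$ with target $z$ in the second part. Let $b$ be an owner with another popular target, lying after the second part and in the first half. Go from $b$ through $t(b)$ to $\bar b$, backwards to $\bar s$, and then to $z$. This route has length
\[
|Q''|-a_0+2b-s+2 ,
\]
and there are at least $\beta/2-O(\eps R)$ choices of $b$. In both families, all but $O(\eps R)$ lengths lie in $[\,|Q''|,|Q'|)$. Since $\max\{\alpha,\beta/2\}\ge(\alpha+\beta)/3$, this window contributes a third of its number of owners, up to $O(\eps R)$. Replace $Q'$ by $Q''$ and continue.

The intervals used for different parts and windows are disjoint, except for an overlap of size at most $\tau\le\eps n$ between the runs and $W_0$. Summing the contributions completes the proof.
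\end{proof}

A \emph{strip} consists of two disjoint paths $X,Y$, its \emph{sides}, both ordered from top to bottom, with the following additional structure. An edge between the sides is a \emph{rung}, and its \emph{depth} is the sum of the distances of its ends from the tops. Two rungs \emph{cross} if their ends occur in strictly opposite orders on $X$ and $Y$. There are disjoint, non-crossing \emph{frame rungs}, the first joining the tops and the last joining the bottoms. They divide the strip into \emph{boxes}. The length of a box or strip is its number of edges in $X\cup Y$. We require every owned edge to have both ends in the interior of a single box of length $o(n)$. A \emph{turn} is a path in the strip between the two tops.

\begin{lem}\label{lem:strip}
In a strip of length $L$ with $m$ owners, the number of lengths of turns is at least
\[
\max\bigl\{\tfrac16m,\ \tfrac2{11}m-2(L-m)\bigr\}-o(n).
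\]
\end{lem}

\begin{proof}
Following \cite{BGS}, consider pairs of disjoint paths from the top of a box to its bottom, using edges of the sides and owned edges. Such pairs can be concatenated. Let $T_i$ be the set of their savings in the $i$th box, relative to the length of the box.

We first show that forgetting $O(|T_i|-1)$ owners of this box leaves only owners of rungs, with at most four of them for each depth. Theorem \ref{thm:linear}(a) deals with chords of the sides. For the rungs owned on $X$ we use the selection argument of \cite[Lemma 3.2]{CHS}. Rank these rungs by their ends on $X$, and also by their ends on $Y$, breaking ties by the first ranking. Let $r$ be the largest number of rungs which cross one rung $e$ and whose ends on $X$ are all above, or all below, that of $e$. The two ranks of any rung differ by at most $r$. If $r\le1$, then at most two rungs have any given depth, since rungs of equal depth cross.

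Suppose that $r\ge2$. Both ranks of every rung crossing $e$ are within $2r$ of the first rank of $e$. Forget the at most $6r+1$ rungs whose first rank is within $3r$ of it. The others lie above or below the smallest pair of sections containing $e$ and the $r$ rungs crossing it. In this pair of sections, let one path use $e$ and let the other use the $r$ rungs. Theorem \ref{thm:linear}(b) gives $cr$ savings. There is also a positive saving, because one of the $r$ rungs is not adjacent to $e$ on $X$. So there are $\Omega(r)$ positive savings. Induction on the families above and below, with $|A+B|\ge|A|+|B|-1$, proves the assertion. The rungs owned on $Y$ are treated in the same way.

Fix $\eps>0$ and apply Lemma \ref{lem:runs}. If the first $i_0$ boxes have $m_0$ owners, then turns along single rungs give $m_0/4-O(\eps n)$ lengths there. Now consider a run of length $\ell$, starting at depth $u$, with $\mu$ owners and modulus $d$. Let the turns of this run have $\rho$ lengths modulo $d$. By Lemma \ref{lem:runs}(ii), the strip has at least $N-O(1)$ lengths of turns in $[u-\tau,u+\ell-\tau)$, where $N=\rho\ell/d$. These intervals are disjoint, and they overlap the lengths from the first $i_0$ boxes in $O(\eps n)$ integers. Ignoring terms $O(1)$, it suffices to show that
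\begin{equation}\label{eq:strip}
N\ge\tfrac2{11}\mu,\qquad\text{or else}\qquad N\ge\tfrac16\mu\ \text{ and }\ \mu\le\tfrac{83}{84}\ell .
\end{equation}
Indeed, in the second case $\frac2{11}\mu-\frac16\mu\le\frac1{66}\ell\le2(\ell-\mu)$.

If $d\le2$, then \eqref{eq:strip} is clear, so let $d\ge3$. If $\rho=1$, apply Lemma \ref{lem:rigid}, in both directions, to the path formed by the sides of the run and its last frame rung. This gives $\mu\le4N$. In general, Lemma \ref{lem:rigid} shows that at most $4\ell/d$ vertices own chords of the sides. Two crossing rungs $xy,x'y'$ give the saving $|x-x'|+|y-y'|-2$. For three pairwise crossing rungs, the saving of the outer two exceeds the sum of the other two savings by $2$, which is impossible as $d\ge3$. So there are at most two owned rungs of each depth, and rungs have at most $4\rho\ell/d$ owners. Hence
\[
\mu\le(4+4\rho)\ell/d .
\]
If $\rho\ge3$, then $N\ge\frac3{16}\mu$. If $\rho=2$, then $N\ge\mu/6$; moreover $N\ge\frac2{11}\ell$ when $d\le11$, and $\mu\le\frac{12}{13}\ell$ when $d\ge13$.

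This leaves $\rho=2$ and $d=12$. Take shortest monotone routes of the two sides using their owned chords, and let $\ell'$ be their total length. By Lemma \ref{lem:rigid}, at most $(\ell-\ell')/3$ vertices own chords of the sides, so $\mu\le\ell-\ell'/3$. Let $S$ be a section omitted by one chord of these routes. Two rungs owned in $S$ with different targets form an ear of the opposite side, which must change its length by a multiple of $12$. By \eqref{eq:two}, the rungs owned in $S$ have at most four targets. If they have only one, their owners occupy at most $\rho=2$ classes modulo $12$. Otherwise, the distance from an owner with a given target to a fixed owner with another target is determined modulo $12$. Either way $S$ has at most $|V(S)|/3+8$ owners of rungs. Therefore $\mu\le\ell/3+\ell/3+9\ell'$. Adding $27$ times the previous bound gives $\mu\le\frac{83}{84}\ell$.
\end{proof}

\subsection{Assembling the proof}

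\begin{prop}\label{prop:stability}
Let $G$ have $n$ vertices, a Hamilton cycle $H$ and minimum degree at least $3$. If $|\cC(G)|\le n/6+o(n)$, then $H$ has at least $n/6-o(n)$ non-overlapping chords of span $3$.
\end{prop}

\begin{proof}
Suppose that it has at most $(\frac16-\kappa)n$, for a fixed $\kappa>0$. Let every vertex own a chord of $H$. Order the vertices $z_1,z_2,\dots$ by decreasing number of owners having them as target, and let this number be $(\alpha_i+o(1))n$ for each fixed $i$. Fix $\eps>0$ small in terms of $\kappa$, and also in terms of $\alpha_1$ if $\alpha_1>0$. Constants in $O(\eps)$ will be absolute.

Fix $h$ with $\sum_{i>h}\alpha_i<\eps$, taking $h=0$ exactly when $\alpha_1=0$. Call $z_1,\dots,z_h$ \emph{hubs}. For $\omega\to\infty$ slowly, at most $\eps n$ owners have targets among $z_{h+1},\dots,z_\omega$. Forget them. The remaining owners whose targets are not hubs are \emph{ordinary}. The \emph{weight} of a vertex is one more than the number of ordinary owners having it as target. Each weight is $o(n)$, and the total weight is at most $2n$.

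\begin{claim}\label{cl:cheap}
Let a cycle with $o(n)$ edges outside $H$ be the union of two paths $P,X$ with common ends, where the vertices outside $P$ have weight at most $10\eps n$. Consider the routes of $X$ whose inner vertices avoid $P$ and the hubs. Their lengths do not form an $\eps$-full set.
\end{claim}

\begin{proof}
Suppose that they include $\beta D_0$ out of $D_0=\Omega(n)$ consecutive integers. Let $\mathcal L$ be the set of lengths of routes of $P$ using only $V(P)$ and the hubs, and put $D=\eps D_0$. Cover $\mathcal L$ greedily by $k$ disjoint intervals $[\ell,\ell+D_0)$ with $\ell\in\mathcal L$. Then $\ran(P)\le k(D_0+D)$, so
\begin{equation}\label{eq:fill}
|\cC(G)|\ge k\beta D_0-1\ge(1-\eps)\beta\ran(P)-1 .
\end{equation}
Lemma \ref{lem:range} applies to $P$ with $m\ge(1-O(\eps))n$.

Suppose first that $H$ has $\Omega(n)$ chords of span $2$. Then some section of $H$ with no hubs and weight at most $\eps n$ has routes of $\Omega(n)$ consecutive lengths. Using this section as $X$ in \eqref{eq:fill}, with $\beta=1$, gives $|\cC(G)|\ge(\frac14-O(\eps))n$, a contradiction. So we may forget the owners of chords of span $2$, and Lemma \ref{lem:range} gives $\ran(P)\ge(\frac13+\frac\kappa4-O(\eps))n$. For $\beta=\frac12-\eps$, inequality \eqref{eq:fill} now gives $|\cC(G)|\ge(\frac16+\frac\kappa8-O(\eps))n$, again a contradiction.
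\end{proof}

Call a cycle $C$ \emph{good} if it has $o(n)$ edges outside $H$ and omits weight $o(n)$. Choose a starting point and a direction on $C$. The \emph{position} $p(v)\in\mathbb R/\mathbb Z$ of a vertex is the fraction of the weight of $C$ which precedes it. We identify arcs of $\mathbb R/\mathbb Z$ with sections of $C$. For each ordinary owner $v$ with $v,t(v)\in C$, put mass $1/n$ at $(p(v),p(t(v)))$ and at its mirror image. Let $\pi$ be the weak limit of these measures. Its marginals are at most twice Lebesgue measure. We call the points of its support \emph{limit chords}; each is a limit of chords of $C$. Weights and $\pi$ are not changed when we forget further owners.

\begin{claim}\label{cl:free}
Let $I,J$ be disjoint open arcs with $\pi(I\times J)>0$, and fix $\xi>0$. There are arcs $I'\subseteq I$ and $J'\subseteq J$, of length at most $\xi$ and without hubs, such that the lengths of the routes of $I'$ in $G[I'\cup J']$ form a $\xi$-full set.
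\end{claim}

\begin{proof}
Take short arcs without hubs for which $\pi(I'\times J')>0$. If $\Omega(n)$ owners in $I'$ have targets in $J'$, apply Lemma \ref{lem:full}. Otherwise the mass comes from owners in $J'$. Choose five limit chords inside $I'\times J'$ with distinct ends, and a monotone triple among them. Reroute $I'$ along an ear formed by chords converging to the outer two. Near the middle limit chord, the owners now lie on the route and their targets lie on a section outside it. So Lemma \ref{lem:full} applies to this route.
\end{proof}

\begin{claim}\label{cl:laminar}
There is a good cycle for which no two limit chords cross.
\end{claim}

\begin{proof}
Call a limit chord \emph{narrow} if its ends are at distance at most $\eps$. For any good cycle, a narrow limit chord crosses no other limit chord. Otherwise, shortcutting along a chord converging to the narrow one deletes a neighbourhood of one end of the other, and keeps a neighbourhood of its second end. Then Claim \ref{cl:free} contradicts Claim \ref{cl:cheap}.

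Choose a good cycle which maximises the mass of the narrow limit chords. The maximum is attained: the set of possible measures $\pi$ is weakly compact by a diagonal argument, and the mass of a closed set is upper semicontinuous. Suppose that $(a,b)$ crosses $(u,v)$. Neither is narrow. None of their four ends lies strictly inside the short arc of a narrow limit chord, since that would produce a crossing with it.

Every neighbourhood of $(a,b)$ has positive mass on points $(a+s,b+t)$ with $st\ne0$. Suppose that every neighbourhood has positive mass with $st>0$. Then there are two crossing chords of $C$ which both converge to $(a,b)$. Their exchange gives a good cycle in which the nearby points with $st>0$ have become narrow. Almost all narrow limit chords remain narrow, so this contradicts maximality. The same applies to $(u,v)$.

Thus mass accumulates at both limit chords with $st<0$, and each is the limit of two disjoint nested chords. The double exchange gives a good cycle in which the nearby points with $st<0$ are narrow. This again contradicts maximality.
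\end{proof}

Fix such a cycle $C$. If $h\ge1$ and $z_1\in C$, put $z_1$ at position $0$. Cut the circle at $0$.

\begin{claim}\label{cl:strips}
After forgetting $O(\eps n)$ owners, we can divide the vertices of $C$ other than the hubs into $O(1)$ sections, some paired and the others \emph{single}, so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The pairs do not cross. Each pair, with its ordinary owners, is a strip whose tops are its outer ends.
\item Every ordinary owner in a single section owns a chord of that section of span $o(n)$.
\item The two sides of each strip are joined by positive $\pi$-mass. Every section of a side which contains $\Omega(n)$ owners, ordinary or not, is joined to the opposite side by positive $\pi$-mass.
\end{enumerate}
\end{claim}

\begin{proof}
Divide $[0,1]$ into equal intervals, so short that the off-diagonal mass between equal or adjacent intervals is less than $\eps$. The limit chords between two non-adjacent open intervals are nested, so they form a chain. A gap between consecutive members of a chain determines a \emph{face}, consisting of one interval on each side. Split the chains at finitely many places so that the remaining faces have total length at most $\eps$, and so that no chain has ends on both sides of the limiting position of a hub within one interval.

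For each resulting chain of positive mass, take the smallest rectangle $I\times J$ carrying its mass. A limit chord from a chain which has an end strictly inside $I$ cannot cross the two extreme members and cannot fit inside $I$. So it lies in $I\times J$, and belongs to the same chain. The same holds for $J$. Hence all the intervals $I,J$ have disjoint interiors, and the pairs do not cross.

For fixed $k$, choose a finite $1/k$-dense set of members of each chain, with distinct ends in the interiors of $I$ and $J$. Take chords converging to them as frame rungs. A box whose two arcs have total length greater than $k^{-1/2}$ coincides with a face up to length $O(1/k)$. Forget all owners in such boxes. Also forget the ordinary owners which neither own an edge inside a box nor satisfy (ii). Since the marginals of $\pi$ are bounded, for $k\to\infty$ slowly we forget $O(\eps n)$ owners in all. Properties (i) and (ii) now hold. Every fixed face has only $o(n)$ owners left. So a section of a side with $\Omega(n)$ owners contains an end of a member of the chain in its interior, which gives (iii).
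\end{proof}

Open $C$ at position $0$ to obtain a path $P$, making $z_1$ its last vertex if $z_1$ is a hub on $C$. There are two choices of direction. Let $m_1$ be the number of ordinary owners in strips, and let $m_2$ be the number of other owners in our sections, so $m_1+m_2\ge(1-O(\eps))n$. Call one of the latter owners \emph{forward} if its target is later on $P$ or outside $P$. Each is forward in at least one direction, and if $h\ge1$, those with target $z_1$ are forward in both. So we can choose the direction such that the number $f$ of forward owners satisfies
\begin{equation}\label{eq:forward}
f\ge\tfrac12(m_2+\alpha_1n)-O(\eps n).
\end{equation}
If a side of a strip has $o(n)$ forward owners, forget them. Every route of $P$ with at least two edges extends to a cycle, so it remains to count lengths of routes.

\medskip\noindent\emph{The procedure.} Cut the sections into $O(K)$ \emph{pieces}, each occupying an arc of length at most $1/K$. Forget the ordinary forward owners whose targets lie in another piece. We let $K\to\infty$ so slowly that the errors arising from all the pieces sum to $o(n)$.

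We treat the pieces from right to left. A strip is \emph{open} from the time we reach its right side until we finish its left side. A route is \emph{intact} if it contains both sides of every open strip. We maintain two routes $Q$ and $R$, both initially $P$ and both containing $P$ up to the end of the next piece. The route $R$ is always intact, and $|Q|\le|R|$. At a piece $W$ we do the following.
\begin{enumerate}
\item Replace $Q$ by a shortest route admissible for $W$, using the forward owners of $W$. We call this a \emph{step}.
\item If $W$ finishes a strip, shortcut $R$ along its top frame rung. If now $|R|<|Q|$, replace $Q$ by $R$.
\item If $Q$ is intact, replace $R$ by $Q$.
\end{enumerate}
Both routes always visit vertices of different pieces in the order of $P$. Since strips do not cross, $R$ remains intact. Neither $|Q|$ nor $|R|$ ever increases.

A step at a piece with $\mu$ forward owners saves at least $\mu$, up to the allowed error. In a single section this follows from Lemma \ref{lem:section}, whose hypothesis holds by Claim \ref{cl:cheap}. In a side, the shortest admissible route keeps at most three owners of $W$ for each hub, so it saves at least $\mu-4h$.

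Call a step \emph{plain} if it takes place in a single section and leaves $Q$ intact. Then $R=Q$ before the step and after rule 3. Thus the lengths provided by Lemma \ref{lem:section} lie, with at most $h+1$ exceptions, in the half-open interval through which $|R|$ falls. Likewise, the turns of a strip give routes with lengths in the interval through which $|R|$ falls in rule 2. These intervals have disjoint interiors.

If $h=0$, every step in a single section is plain. Only $O(\eps n)$ vertices of strips are not ordinary owners. So Lemmas \ref{lem:section} and \ref{lem:strip} give
\[
|\cC(G)|\ge\tfrac12f+\tfrac2{11}m_1-O(\eps n)\ge\bigl(\tfrac2{11}-O(\eps)\bigr)n ,
\]
a contradiction. From now on let $h\ge1$.

\medskip\noindent\emph{The count.} Put mass $1/n$ at $\ell/n$ for every length $\ell$ of a route of $P$, and let $\theta$ be the density of the weak limit. We define three more densities in the same way. For a step with $\mu$ forward owners, put mass $1/(3n)$ at each of the $\mu$ lengths starting from the new value of $|Q|$, stopping before the old value if necessary. The plain steps define $\nu_1$, and the other steps define $\nu_2$. For a box with $\mu$ ordinary owners which starts at depth $u$, put mass $1/(6n)$ at each of the $\mu$ lengths starting from $|R|+u$, where $R$ is the route just after its strip is shortcut. This defines $\nu_3$. We have
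\begin{equation}\label{eq:nu}
\nu_1+\nu_2\le\tfrac13,\qquad \nu_3\le\tfrac16,\qquad \nu_1+\nu_3\le\theta
\end{equation}
almost everywhere. The first two bounds hold because $|Q|$ and $|R|$ never increase. For the third, fix an interval of lengths. Apply Lemma \ref{lem:section} to the plain steps lying inside it, and Lemma \ref{lem:strip} to the part of each strip whose boxes lie inside it. At most two plain steps or boxes straddle its ends, and they carry mass $o(1)$.

\begin{claim}\label{cl:half}
We have $\theta\ge\frac12$ almost everywhere on the set where $\nu_2>0$.
\end{claim}

\begin{proof}
Let $I,J$ be disjoint open arcs with $\pi(I\times J)>0$. Say that a route \emph{separates} them if it contains one as a section and avoids the other. Let $E$ be the closed set of limits of $|Q|/n$ over routes $Q$ which contain $I$ and avoid $J$. By Claim \ref{cl:free}, for every $\xi>0$ there is an interval $N_\xi$ of positive length, within $O(\xi)$ of $0$, such that the average of $\theta$ over $s+N_\xi$ is at least $\frac12-\xi$ for all $s\in E$. As $\xi\to0$, these averages converge to $\theta$ in $L^1$. Hence $\theta\ge\frac12$ almost everywhere on $E$.

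So it suffices to find, for every large fixed $k$, finitely many pairs $I,J$ with the following property. After each step which is not plain, $Q$ separates one of the pairs, except for steps involving $O(h^2n/k)$ forward owners in total.

For every strip take one pair of arcs inside its two sides. Next let $S$ be a side with $\Omega(n)$ forward owners, and let $S'$ be the opposite side. Cut $S$, from left to right, into sections $S_1,\dots,S_k$ with almost equal numbers of forward owners. By Claim \ref{cl:strips}(iii), there are arcs $I_j\subseteq S_j$ and $J_j\subseteq S'$ with $\pi(I_j\times J_j)>0$. By Claim \ref{cl:laminar}, we can take the $J_j$ disjoint and in monotone order. Include all these pairs.

While a strip is open, $Q$ meets each of its sides in at most $h+1$ sections, since $Q$ can enter or leave the interior of a side only through a hub. A step outside that side keeps or deletes each such section entirely. The steps in $S$ keep only $o(n)$ of the forward owners which they treat. So after these steps $Q$ contains no treated $S_j$ entirely, and it avoids at least one out of any $2h+3$ treated sections $S_j$.

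Consider a step in a single section which is not plain. The right side of some open strip is not contained in $Q$, while its left side is. When we finished that right side, or when $Q$ was last replaced by $R$ after that time, $Q$ either contained the whole side or avoided one of its sections $S_j$. In the first case the side has since been deleted entirely. In both cases $Q$ separates one of our pairs.

Now consider a step whose piece starts in $S_j$. Look at the sections in which $Q$ met $S'$ when we reached $S$. For all but $O(h^2)$ values of $j$, we have $1<j\le k-2h-3$, and the smallest arc containing $J_{j-1},\dots,J_{j+2h+3}$ contains no end of those sections. After the step, $Q$ then either avoids this arc or contains it. In the first case $Q$ separates $I_{j-1},J_{j-1}$. In the second it separates $I_i,J_i$ for some $j<i\le j+2h+3$.
\end{proof}

By \eqref{eq:nu} and Claim \ref{cl:half}, $\theta\ge\nu_1+\nu_2+\nu_3$ almost everywhere. Integrating and using \eqref{eq:forward}, we get
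\[
|\cC(G)|\ge\tfrac13f+\tfrac16m_1-o(n)\ge\Bigl(\frac{1+\alpha_1}6-O(\eps)\Bigr)n .
\]
Since $\eps$ is small in terms of $\alpha_1>0$, this is the final contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there are arbitrarily large graphs $G$ as in the theorem with $|\cC(G)|<n/6+3$, and fix a Hamilton cycle $H$ in each. By Proposition \ref{prop:stability}, $H$ has a family $\mathcal S$ of $s\ge n/6-o(n)$ non-overlapping chords of span $3$. They give the cycle lengths $n,n-2,\dots,n-2s$, so $G$ has only $o(n)$ other cycle lengths.

Let a chord divide $H$ into paths $A$ and $B$, where $A$ contains $t\ge s/2-1$ members of $\mathcal S$. Then $|A|+1-2j$ is a cycle length for $0\le j\le t$. These $\Omega(n)$ lengths must have the parity of $n$, so $|B|$ is odd. Since $s-t\le|B|/3+2$, the least of them is at most $n-2s-|B|/3+5$, so $|B|=o(n)$. Thus every chord has odd span $o(n)$.

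Next, every family of non-overlapping chords has total saving $g\le n/3+o(n)$. Indeed, for fixed $\xi>0$ take a section of length $\xi n$ containing $\Omega(n)$ members of $\mathcal S$. Use the chords of the family lying outside this section one at a time, and fill the gaps with those members of $\mathcal S$. This gives $(g-\xi n)/2-o(n)$ cycle lengths.

Choose a chord at each vertex. Direct $H$ so that at least $n/2$ vertices are \emph{forward}, meaning that they are the first vertex of the short section spanned by their chord. Map each forward vertex to the other end of its chord, and every other vertex to its successor on $H$. A periodic orbit of this map has at most $n$ steps and winds around $H$ some number $w$ of times. If $w\ge2$, then a part of it with at most $n/2+1$ steps advances between $n-o(n)$ and $n$ edges along $H$. Its chords save $n/2-o(n)$, which is impossible. Hence $w=1$.

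The chords of the orbit are therefore non-overlapping. Every forward vertex starts one of them or is skipped by one, so their spans sum to at least $n/2$. A chord of span $u$ saves $u-1$, which is $\frac23u$ for $u=3$ and at least $\frac45u$ for $u\ge5$. So their total saving $g$ is at least $n/3$. As $g\le n/3+o(n)$, we also see that $\Omega(n)$ of them have span $3$. All their savings are even and $o(n)$, so every even number from $0$ to $g$ is the saving of a subfamily. This gives at least $n/6+1$ cycle lengths, all greater than $n/2$.

Finally, we find two short lengths. A chord of span $3$ gives a $4$-cycle, and a chord of any other span gives a second length of size $o(n)$. Suppose that all chords have span $3$, and label the vertices along $H$ so that $v_0v_3$ is a chord. Either $v_{-2}v_1$ or $v_2v_5$ is a chord, or both $v_1v_4$ and $v_{-1}v_2$ are chords. In each case there are chords $v_iv_{i+3}$ and $v_{i+2}v_{i+5}$, and then $v_iv_{i+1}v_{i+2}v_{i+5}v_{i+4}v_{i+3}$ is a $6$-cycle. Hence $|\cC(G)|\ge n/6+3$, a contradiction.
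\end{proof}

\section{Concluding remarks}

We have determined the smallest possible size of the cycle spectrum of a large Hamiltonian graph of minimum degree at least $3$. Because of the limiting arguments, the proof gives no explicit threshold for $n$, and it would be interesting to know the true one.

For minimum degree $k\ge4$, the construction of Jacobson and Lehel with $K_{k,k}$ in place of $K_{3,3}$ has $\frac{k-2}{2k}n+k$ cycle lengths. It is natural to expect this to be optimal for large $n$ divisible by $2k$, but our argument does not prove it. One obstacle is that we use the edges to hubs in only one direction along the cycle. This loses a factor of $2$, which we can afford when the goal is $n/6$.

Chen, Hao and Shan \cite{CHS} asked for the best constant when only the cycles through a prescribed edge are counted. Our proof chooses where to open the cycle, so it does not settle this version. We expect the answer to be $\frac16$ there as well.

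\end{document}
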